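\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}

\title[Homogenisation of Ostwald ripening]{Homogenisation of Ostwald ripening with freely deforming particles in systems of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

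\begin{document}

\begin{abstract}
We derive the Lifshitz--Slyozov--Wagner theory of Ostwald ripening from the three-dimensional Mullins--Sekerka flow, without constraining the shapes or positions of the particles during the evolution. For dilute and initially almost spherical particles, we construct the classical solution on any prescribed time interval, through all extinctions. Every particle follows a characteristic of the mean-field model, up to an error whose constant depends neither on the number of particles nor on the size of the system. Hence, the system may be smaller than, comparable to or arbitrarily larger than the screening length. Independently distributed particles are admitted whenever the expected number of initial overlaps tends to zero. The proof transforms each particle onto a reference ball and treats the parameters of the transformation as internal variables.
\end{abstract}

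\maketitle
\tableofcontents

\section{Introduction}
In the late stage of a phase separation, the minority phase often consists of many small particles which exchange mass by diffusion. Large particles grow, while small ones shrink and disappear. This process, known as Ostwald ripening, governs for instance the ageing of alloys (cf.~\cite{Voo85}). On the scale of the particles, it is described by the Mullins--Sekerka free boundary problem. On the scale of the sample, one uses the theory of Lifshitz, Slyozov and Wagner (LSW), which couples a transport equation for the size distribution with a mean field (cf.~\cite{LS61}, \cite{Wag61}). This theory presupposes that the particles are balls at fixed positions. The free boundary problem preserves neither property, and a quickly growing ball is even linearly unstable (cf.~\cite{MS63}).

Most rigorous derivations of the LSW theory start from a reduced model in which the spherical shape is imposed. In this setting, Niethammer obtained the classical LSW equation for vanishing capacity density \cite{Nie99}. Niethammer and Otto treated systems as large as the screening length, i.e.~the effective range of the interaction, and found a spatially inhomogeneous extension \cite{NO01}. Correctors and error estimates are given in \cite{GN02}. For the monopole approximation, Niethammer and Vel\'azquez considered larger systems and random data \cite{NV04a}.

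The unconstrained flow has classical solutions for short times (cf.~\cite{CHY96}, \cite{ES98}). Alikakos and Fusco showed that a given finite number of small, almost spherical particles stay almost spherical and obey the LSW ordinary differential equations to leading order \cite{AF03}. Building on these expansions, Alikakos, Fusco and Karali passed to continuum limits below and at the screening length, taking into account the deformation and the motion of the centres \cite{AFK04}. These two works are the closest to the present one. To our knowledge, no result for the unconstrained flow covers systems much larger than the screening length or independently distributed centres, or bounds the error of every particle with a constant independent of their number.

A related difficulty occurs in porous media with evolving microstructure, where it is handled by a transformation to a fixed geometry (cf.~\cite{Pet07}). Wiedemann and Peter \cite{WP23} and, independently, Gahn and Pop \cite{GP23} used this for spherical grains whose growth depends on the solution. In \cite{WP23}, a single generic cell transformation is parametrised by the radius. The differential equations for the radii are compared with their limit by Gronwall's lemma, and the radius persists as an internal variable of the effective model. More recently, spherical particles in dilute regimes have been studied in \cite{EH26}, and membranes of changing shape have been homogenised in \cite{Ede26}, locally in time and without topological changes.

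In this article, we carry the idea of \cite{WP23} over to the Mullins--Sekerka flow. The parameters of the transformation are now the centre, the radius and a shape function, as in \cite{AF03}, and the radius is allowed to reach zero. We introduce one number $\delta$ which measures the diluteness of the initial configuration, its distance from a given size distribution and the deviation of the particles from balls. For every $T$ and all sufficiently small $\delta$, we prove that the flow exists on $[0,T]$ and agrees with the LSW model up to an error $C\delta$, particle by particle (Theorems \ref{thm:main} and \ref{thm:back}). Neither $C$ nor the threshold for $\delta$ depends on the number of particles or on the size of the system.

Two estimates give this uniformity. First, in the natural time scale of a particle of radius $R$, the destabilising term carries a factor $R$. This allows us to apply Gronwall's lemma in physical time, although extinction takes infinitely long in the natural time. Second, the time integral of the mean field, increased by a constant, is a strict supersolution of the screened field equation. It controls the long-range interaction in systems of any size. We borrow the comparison of volumes in the supremum norm from \cite{NP00} and the use of maximum principles for screening from \cite{NV06}. Our assumptions keep the particles apart, so that collisions are not treated, and we do not claim that the rates are optimal.

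The remainder is arranged as follows. Section 2 states the microscopic model \eqref{eq:MS1}--\eqref{eq:MS3} and transforms it into the system \eqref{eq:trans} on the unit sphere. Section 3 contains the local existence and the uniform estimates for the near field and the shapes. In section 4, we solve the limit problem and compare it with the transformed system, which also yields existence up to time $T$. In section 5, we return to the physical quantities and verify the assumptions for deterministic and random configurations.

We write $\|\cdot\|_s$ for the norm of the H\"older space $C^s\coloneqq C^s(\Sp)$, and $C^s_\perp$ for the subspace orthogonal to the spherical harmonics of degrees $0$ and $1$. Throughout, $\alpha\coloneqq 1/2$. We set $G(x)\coloneqq(4\pi|x|)^{-1}$, $\one_+\coloneqq\one_{(0,\infty)}$ and $r(v)\coloneqq(3\max\{v,0\})^{1/3}$, so that a ball of volume $4\pi v$ has radius $r(v)$. We fix a smooth radial function $\varphi\geq0$ with support in the unit ball, $\varphi(0)>0$ and $\int\varphi=1$, and put $\varphi_\ell\coloneqq\ell^{-3}\varphi(\cdot/\ell)$. The letters $C,c$ denote positive generic constants, whose dependencies are stated where they are used.

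\section{The mathematical model}
We measure lengths in units of a typical particle radius and consider $N$ particles $P_i(t)$ in the torus $\T\coloneqq\R^3/(L\Z)^3$. All objects are identified with their periodic extensions to $\R^3$. Unless stated otherwise, the indices $i,j$ run over all periodic copies of the particles. Let $\Gamma_i(t)\coloneqq\partial P_i(t)$ and $\Gamma(t)\coloneqq\bigcup_i\Gamma_i(t)$. The Mullins--Sekerka problem reads
\begin{align}
\label{eq:MS1} \Delta u&=0 &&\text{in }\T\setminus\Gamma(t),\\
\label{eq:MS2} u&=H &&\text{on }\Gamma(t),\\
\label{eq:MS3} V&=[\partial_nu] &&\text{on }\Gamma(t).
\end{align}
Here, $u$ is the chemical potential, $n$ is the outer normal of the particles, $V$ is the velocity in the direction $n$ and $[\,\cdot\,]$ is the outer minus the inner trace. The mean curvature $H$ is normalised to be $1/R$ on a sphere of radius $R$. Since $\int_{\Gamma(t)}[\partial_nu]=0$ on the torus, the total volume of the particles is conserved.

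For $\xi\in\R^3$, $R>0$ and small $\sigma\in C^{3+\alpha}_\perp$, we define the surface
\[
S(\xi,R,\sigma)\coloneqq\{\xi+R(1+\sigma(y))y\mid y\in\Sp\}.
\]
Let $A\geq1$ be fixed. The initial condition is
\begin{equation}\label{eq:init}
\Gamma_i(0)=S(X_i,r(v_i^0),\sigma_i^0)\qquad\text{with }v_i^0\in(0,A].
\end{equation}
We compare these data with a number density $\rho f_0(x,v)$. The constant $\rho>0$ is the typical number of particles per unit volume and hence, in our units, the order of the volume fraction. The Borel function $f_0:\T\times(0,\infty)\to\R$ is assumed to satisfy, for every $x$,
\begin{equation}\label{eq:f0}
0\leq f_0\leq A,\qquad f_0(x,v)=0\ \text{ for }v>A,\qquad\int_0^Avf_0(x,v)\,dv\geq A^{-1}.
\end{equation}
We assume that there are a number $\delta\in(0,1)$ and a length $\ell$ such that
\begin{gather}
\label{eq:A1} \delta^{-1}\leq\ell\leq\delta\rho^{-1/2},\\
\label{eq:A2} \sum_{j\neq i,\ |X_j-X_i|\leq3\ell}\frac1{|X_j-X_i|}\leq\delta,\\
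\label{eq:A3} \Big|\frac1\rho\sum_{j:\,v_j^0>s}\varphi_\ell(x-X_j)-\int_s^\infty f_0(x,v)\,dv\Big|\leq\delta,\\
\label{eq:A4} \|\sigma_i^0\|_{3+\alpha}\leq\delta
\end{gather}
for all $i$, all $x$ and all $s\geq0$. The screening length is $\rho^{-1/2}$. Thus, we ask for an intermediate scale $\ell$ on which the particles interact weakly but already sample $f_0$. All four conditions are local and impose no upper bound on $L$ or $N$. Examples are given in Corollary \ref{cor:examples}.

By \eqref{eq:A1}--\eqref{eq:A2}, and by \eqref{eq:A3} with $s=0$ and a covering argument, we have
\begin{equation}\label{eq:count}
|X_i-X_j|\geq\delta^{-1}\ \text{ for }i\neq j,\qquad\#\{j\mid|X_j-x|\leq2\ell\}\leq C\rho\ell^3,
\end{equation}
where $C$ depends only on $A$.

\subsection{Notion of solution}
Small particles vanish in finite time. We include this in the usual notion of a classical solution.

\begin{defi}\label{def:sol}
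A \emph{solution} on $[0,T]$ consists of extinction times $t_i\in(0,T]\cup\{\infty\}$ and of particles $P_i(t)$ with disjoint closures, defined for $t\in[0,T]$ with $t<t_i$, such that the following holds.
\begin{enumerate}
\item Locally in time, $\Gamma_i$ is a normal graph over a fixed smooth closed surface. The height function is bounded in $C^{3+\alpha}$, Lipschitz continuous in time and, away from the times $t_j$, continuously differentiable.
\item If $t_i\leq T$, then $P_i(t)$ shrinks to a point as $t\uparrow t_i$.
\item The equations \eqref{eq:MS1}--\eqref{eq:MS3} hold at all times other than the $t_j$.
\end{enumerate}
Particle $i$ is called \emph{present} if $t<t_i$. Otherwise, we set $P_i(t)\coloneqq\emptyset$.
\end{defi}

\subsection{Transformation of the domain}
\subsubsection{Generic transformation of the reference particle}
We choose $\zeta\in C_c^\infty((\frac12,2))$ with $\zeta(1)=1$ and define
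\[
\psi_\sigma(y)\coloneqq\big(1+\zeta(|y|)\,\sigma(y/|y|)\big)y .
\]
If $\sigma$ is small in $C^1$, this is a diffeomorphism of $\R^3$ which maps $\Sp$ onto $S_\sigma\coloneqq S(0,1,\sigma)$. An outer normal vector at $\psi_\sigma(y)$ is
\[
\nu_\sigma(y)\coloneqq y-\frac{\nabla_{\Sp}\sigma(y)}{1+\sigma(y)},\qquad\text{with }\ y\cdot\nu_\sigma(y)=1.
\]
Let $\cH(\sigma)$ be the mean curvature of $S_\sigma$, pulled back to $\Sp$. For a function $g$ on $\Sp$, let $z$ be the continuous function which is harmonic in $\R^3\setminus S_\sigma$, vanishes at infinity and satisfies $z\circ\psi_\sigma=g$ on $\Sp$. We set $\Lambda(\sigma)g\coloneqq-[\partial_nz]\circ\psi_\sigma$.

\begin{lemma}[Dependence on the shape]\label{lem:shape}
Let $\beta\in(0,1)$ and $k\in\{0,1\}$. The maps $\sigma\mapsto\cH(\sigma)\in C^{1+\beta}$ and $\sigma\mapsto\Lambda(\sigma)\in\mathcal L(C^{k+1+\beta},C^{k+\beta})$ are smooth near $0$ in $C^{3+\beta}$. Moreover, $\cH(0)=1$, and every spherical harmonic $Y$ of degree $m$ satisfies
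\begin{gather*}
D\cH(0)Y=\tfrac12(m-1)(m+2)Y,\\
\Lambda(0)Y=(2m+1)Y,\qquad(D\Lambda(0)Y)1=(m-1)Y.
\end{gather*}
\end{lemma}
\begin{proof}
The curvature is a smooth function of $\sigma$ and its first two derivatives, with linearisation $-\sigma-\frac12\Delta_{\Sp}\sigma$.

On both sides of $\Sp$, the function $\hat z\coloneqq z\circ\psi_\sigma$ solves
\[
\Delta\hat z=\div\big((I-A_\sigma)\nabla\hat z\big),\qquad A_\sigma\coloneqq\det(D\psi_\sigma)D\psi_\sigma^{-1}D\psi_\sigma^{-\top}.
\]
The matrix $I-A_\sigma$ is supported in $B_2(0)$, vanishes for $\sigma=0$ and depends smoothly on $\sigma$ in the $C^{2+\beta}$-norm. Consider the interior and the decaying exterior Dirichlet problem for $\Delta\hat z=\div F$, with $F$ supported in $B_2(0)$. By the Schauder estimates (cf.~\cite[Chapters 6 and 8]{GT01}), their solution operators map $(F,g)\in C^{k+\beta}\times C^{k+1+\beta}$ boundedly to $\hat z\in C^{k+1+\beta}$. Thus, $\hat z$ is given by a Neumann series, and $\Lambda$ is smooth.

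For $\sigma=0$ and $g=Y$, we have $z=|x|^mY$ inside and $z=|x|^{-m-1}Y$ outside, which gives $\Lambda(0)$. For $\sigma=sY$ and $g=1$, we have $z=1$ inside. Outside, the harmonic function $|x|^{-1}+s|x|^{-m-1}Y$ has the boundary values $1+O(s^2)$ in $C^{k+1+\beta}$. Its normal derivative is $-1-s(m-1)Y+O(s^2)$, which gives the last formula.
\end{proof}

\subsubsection{Scaling of the transformation}
For a particle with $\Gamma_i=S(\xi_i,R_i,\sigma_i)$, we use the transformation $\psi_i\coloneqq\xi_i+R_i\psi_{\sigma_i}$.

If a solution has this form at a time $t_0$, with $\sigma_i$ small in $C^1$, then it keeps this form near $t_0$. Indeed, $\Gamma_i(t)$ is a radial graph $\varrho(t,\xi,\cdot)$ about every point $\xi$ near $\xi_i(t_0)$. At $(t_0,\xi_i(t_0))$, we have $\nabla_\xi\varrho=-\nu_{\sigma_i}$, which is close to $-y$. By the implicit function theorem, the condition $\int_{\Sp}\varrho\,y=0$ determines $\xi_i(t)$. Then, $R_i(t)$ is the mean value of $\varrho$ and $\sigma_i=\varrho/R_i-1$. These parameters inherit the regularity stated in Definition \ref{def:sol}.

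As internal variable, we use
\begin{equation}\label{eq:vi}
v_i(t)\coloneqq\tfrac13R_i(t)^3\ \text{ for }t<t_i,\qquad v_i(t)\coloneqq t_i-t\ \text{ for }t\geq t_i .
\end{equation}
Thus, particle $i$ is present if and only if $v_i>0$.

\subsection{Transformation of the law of motion}
Given the surfaces, let $u$ solve the Dirichlet problem \eqref{eq:MS1}--\eqref{eq:MS2}. Let $\mu_i$ be the measure on $\Gamma_i$ with surface density $[\partial_nu]$, and $\mu_i\coloneqq0$ for extinct particles. Then,
\begin{equation}\label{eq:mu}
\Delta u=\sum_j\mu_j\quad\text{in }\R^3 .
\end{equation}
The \emph{external field} $h_i\coloneqq u+G*\mu_i$ is harmonic away from the other particles. The function $z\coloneqq G*\mu_i$ vanishes at infinity and satisfies $z=h_i-H$ and $-[\partial_nz]=[\partial_nu]$ on $\Gamma_i$. After scaling, this means
\begin{equation}\label{eq:flux}
R_i^2\,[\partial_nu]\circ\psi_i=\Lambda(\sigma_i)\big(g_i-\cH(\sigma_i)\big),\qquad g_i\coloneqq R_i\,h_i\circ\psi_i|_{\Sp}.
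\end{equation}
On the other hand,
\[
|\nu_{\sigma_i}|\,V\circ\psi_i=\dot R_i(1+\sigma_i)+\dot\xi_i\cdot\nu_{\sigma_i}+R_i\dot\sigma_i .
\]
The operator $\mathcal K(\sigma)(p,q,w)\coloneqq p(1+\sigma)+q\cdot\nu_\sigma+w$ is an isomorphism from $\R\times\R^3\times C^{k+\beta}_\perp$ onto $C^{k+\beta}$ for $\sigma=0$, and hence for small $\sigma$. We define
\[
\M(\sigma)g\coloneqq\mathcal K(\sigma)^{-1}\big(|\nu_\sigma|\Lambda(\sigma)g\big).
\]
Then, \eqref{eq:MS3} is equivalent to the following system for the present particles:
\begin{equation}\label{eq:trans}
\big(R_i^2\dot R_i,\ R_i^2\dot\xi_i,\ R_i^3\dot\sigma_i\big)=\M(\sigma_i)\big(g_i-\cH(\sigma_i)\big).
\end{equation}
By Lemma \ref{lem:shape}, $\M$ is smooth near $0$ with values in $\mathcal L(C^{k+1+\beta},\R\times\R^3\times C_\perp^{k+\beta})$ for $k\in\{0,1\}$, and
\begin{equation}\label{eq:M0}
\M(0)1=(1,0,0).
\end{equation}
We denote the last component of $\M$ by $\M_\perp$.

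\begin{lemma}[Equation for the shape]\label{lem:lin}
The last component of \eqref{eq:trans} reads
\begin{equation}\label{eq:sigma}
R_i^3\dot\sigma_i+\A\sigma_i=\cN(\sigma_i)+\M_\perp(\sigma_i)g_i ,
\end{equation}
where $\A\in\mathcal L(C_\perp^{3+\beta},C_\perp^\beta)$ multiplies the spherical harmonics of degree $m\geq2$ by
\[
\lambda(m)\coloneqq\tfrac12(2m+1)(m-1)(m+2)+m-2\geq10 .
\]
Moreover, $\cN(0)=0$ and, for small $\sigma,\sigma'\in C_\perp^{3+\beta}$,
\begin{equation}\label{eq:N}
\|\cN(\sigma)-\cN(\sigma')\|_\beta\leq C_\beta\big(\|\sigma\|_{3+\beta}+\|\sigma'\|_{3+\beta}\big)\|\sigma-\sigma'\|_{3+\beta}.
\end{equation}
\end{lemma}
\begin{proof}
The smooth map $\sigma\mapsto\M_\perp(\sigma)\cH(\sigma)$ vanishes at $0$. Let $\A$ be its derivative there and $\cN(\sigma)\coloneqq\A\sigma-\M_\perp(\sigma)\cH(\sigma)$. This gives \eqref{eq:sigma} and \eqref{eq:N}. For $\sigma=sY$ with $Y$ of degree $m\geq2$, Lemma \ref{lem:shape} and $|\nu_\sigma|=1+O(s^2)$ yield
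\[
|\nu_\sigma|\Lambda(\sigma)\cH(\sigma)=1+(\lambda(m)+1)\sigma+O(s^2)=\mathcal K(\sigma)(1,0,\lambda(m)\sigma)+O(s^2).
\]
This identifies $\A$, because every element of $C_\perp^{3+\beta}$ is a limit of finite sums of spherical harmonics in $C^{3+\beta'}$ for $\beta'<\beta$.
\end{proof}

\section{Existence and uniform a priori estimates}
We begin with a maximal regularity estimate of the type introduced in \cite{DG79}. It rests on two classical facts about spherical harmonics (cf.~\cite[Chapters 2 and 4]{DX13}, \cite{Rag71}). Let $\Pi_m$ be the projection onto the harmonics of degree $m$. First,
\begin{equation}\label{eq:mult}
\Big\|\sum_m\chi(2^{-k}m)\Pi_m\Big\|_{L^\infty\to L^\infty}\leq C\|\chi\|_{C^3}
\end{equation}
for all $k\geq0$ and $\chi\in C_c^\infty((\frac14,4))$. Second, let $D_k\coloneqq\sum_m\chi_0(2^{-k}m)\Pi_m$, where $\chi_0\in C_c^\infty((\frac12,2))$ generates a dyadic partition of unity. Then, for non-integer $s>0$, the expression $\sup_{k\geq1}2^{ks}\|D_k\sigma\|_\infty$ characterises $C^s_\perp$ and is an equivalent norm on it.

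\begin{lemma}\label{lem:maxreg}
Let $\beta\in(0,1)$. Assume that $\sigma,F_1,F_2$ have no components of degree $0$ or $1$ and that $\partial_\tau\sigma+\A\sigma=F_1+F_2$ holds for every spherical-harmonic coefficient. Then, with $C_\beta$ independent of $\tau$,
\[
\|\sigma(\tau)\|_{3+\beta}\leq C_\beta\bigg(\|\sigma(0)\|_{3+\beta}+\sup_{(0,\tau)}\|F_1\|_\beta+\Big(\int_0^\tau\|F_2\|_{1+\beta}^4\Big)^{1/4}\bigg).
\]
\end{lemma}
\begin{proof}
For $k\geq3$, the polynomials $x\mapsto8^{-k}\lambda(2^kx)$ are uniformly positive and bounded in $C^3$ on $[\frac14,4]$. We apply \eqref{eq:mult} to $\chi(x)\exp(-\tau\lambda(2^kx))$, where $\chi=1$ on $[\frac12,2]$, and get
\[
\|e^{-\tau\A}D_k\sigma\|_\infty\leq Ce^{-c8^k\tau}\|D_k\sigma\|_\infty .
\]
For $k\in\{1,2\}$, this holds because the range of $D_k$ has finite dimension and $\lambda(m)\geq10$. The function $\tau\mapsto e^{-c8^k\tau}$ has the norm $C8^{-k}$ in $L^1(0,\infty)$ and the norm $C8^{-3k/4}\leq C4^{-k}$ in $L^{4/3}(0,\infty)$. The claim follows from Duhamel's formula for each $D_k\sigma$ and the H\"older inequality.
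\end{proof}

In the rest of this section, $K\geq1$ is fixed and $\delta\leq(18K)^{-1}$. A \emph{state} is a family $p=(\xi_i,R_i,\sigma_i)_i$ of parameters for a non-empty set of present particles. We call it \emph{$(K,\eta)$-bounded} if
\[
0<R_i<K,\qquad|\xi_i-X_i|<1,\qquad\|\sigma_i\|_{3+\alpha}\leq\eta .
\]
We always take $\eta\leq\eta_0$, where $\eta_0\leq\frac12$ is a sufficiently small absolute constant. In particular, the results of section 2 apply for $\beta\in\{\frac14,\frac12\}$, and $P_i\subset B_{2R_i}(\xi_i)\subset B_{3K}(X_i)$. By \eqref{eq:count}, the balls $B_i\coloneqq B_{4K}(X_i)$ have disjoint closures, and $h_i$ is harmonic in $B_i$.

\begin{prop}[Local existence and uniqueness]\label{prop:local}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $0<\eta\leq\eta_0$ and let a $(K,c_0\eta)$-bounded state be given at the time $t_0$. Then, there is a solution on some interval $[t_0,t_0+\e]$ which starts from this state and is $(K,\eta)$-bounded. Every solution which starts from this state coincides with it for a short time.
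\end{prop}
\begin{proof}
We mark the given state by an asterisk. The number $\e$ may depend on it, and $o(1)$ refers to $\e\to0$. Let $\mathcal B$ be the set of states with
\[
|\xi_i-\xi_i^*|+|R_i-R_i^*|\leq\e^{1/2},\qquad\|\sigma_i\|_{3+\alpha}\leq\eta .
\]

\paragraph{$\bullet$ Lipschitz continuity of the external fields}
For $p\in\mathcal B$, we glue the maps
\[
\xi_i^*+R_i^*y\ \mapsto\ \xi_i^*+R_i^*y+\zeta(|y|)\Big(\xi_i-\xi_i^*+\big(R_i(1+\sigma_i(y/|y|))-R_i^*\big)y\Big)
\]
by the identity. For small $\e$, this gives a diffeomorphism of $\T$ which maps the balls $B_{R_i^*}(\xi_i^*)$ onto the particles. It transforms \eqref{eq:MS1}--\eqref{eq:MS2} into uniformly elliptic Dirichlet problems in divergence form on fixed smooth domains. Their coefficients and boundary values are bounded and Lipschitz continuous functions of $p$ with values in $C^{2+\alpha}$ and $C^{1+\alpha}$, respectively.

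We apply the energy and Schauder estimates to the solutions and to their differences. Thus, the transformed potential is bounded and Lipschitz continuous in $p$, with values in $C^{1+\alpha}$ of each phase. The transformation is the identity near $\partial B_i$, and $\partial B_i$ has distance at least $K$ from $\Gamma_i$. Hence, $h_i=u+G*\mu_i$ is bounded and Lipschitz continuous in $p$ in the supremum norm on $\partial B_i$. By the maximum principle and the interior estimates for harmonic functions, the same holds in every $C^k(B_{3K}(X_i))$. Consequently, $p\mapsto g_i\in C^{2+\alpha}$ is bounded and Lipschitz continuous on $\mathcal B$. The constants depend on the given state but not on $\e$. The argument also applies with $\frac14$ in place of $\alpha$.

\paragraph{$\bullet$ Contraction}
Consider the paths $p:[t_0,t_0+\e]\to\mathcal B$ for which $\xi_i$, $R_i$ and $\sigma_i\in C(\Sp)$ are continuous. They form a complete metric space for
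\[
d(p,p')\coloneqq\sup_{t,i}\Big(\|\sigma_i-\sigma_i'\|_{3+\alpha}+\e^{-1/2}\big(|\xi_i-\xi_i'|+|R_i-R_i'|\big)\Big).
\]
By interpolation, $\sigma_i$ is continuous with values in $C^{3+1/4}$, so that the right-hand side of \eqref{eq:trans} is continuous in time.

Given $p$, we define a new path $\tilde p$ starting from the given state. We obtain $\tilde R_i,\tilde\xi_i$ by integrating the expressions for $\dot R_i,\dot\xi_i$ which \eqref{eq:trans} gives along $p$. With $\tau\coloneqq(t-t_0)/(R_i^*)^3$ and $q_i\coloneqq(R_i^*/R_i)^3=1+o(1)$, we obtain $\tilde\sigma_i$ from
\[
\partial_\tau\tilde\sigma_i+\A\tilde\sigma_i=(1-q_i)\A\sigma_i+q_i\cN(\sigma_i)+q_i\M_\perp(\sigma_i)g_i .
\]
We use Lemma \ref{lem:maxreg}, with the last term as $F_2$, and \eqref{eq:N}. With an absolute constant $C$, this yields
\begin{gather*}
|\tilde\xi_i-\xi_i^*|+|\tilde R_i-R_i^*|=O(\e),\qquad\|\tilde\sigma_i\|_{3+\alpha}\leq Cc_0\eta+C\eta^2+o(1),\\
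d(\tilde p,\tilde p')\leq(C\eta+o(1))\,d(p,p').
\end{gather*}
For the last estimate, note that $|q_i-q_i'|=O(\e^{1/2})\,d(p,p')$. Moreover, $\tilde\sigma_i$ is continuous in time, since its dyadic series converges uniformly. For $c_0$, $\eta_0$ and $\e$ small, $p\mapsto\tilde p$ is a contraction. Its fixed point solves \eqref{eq:trans} and is continuously differentiable in time.

\paragraph{$\bullet$ Uniqueness}
Near $t_0$, any other solution is described by parameters which solve \eqref{eq:trans}. Its centres and radii are Lipschitz continuous. Its shapes are continuous in $C^{3+1/4}$ and thus remain of size $O(\eta)$ in this norm for a short time. The contraction estimate with $\frac14$ in place of $\alpha$ shows that the two solutions agree.
\end{proof}

The next lemma concerns a single instant. It expresses the external fields by the locally averaged potential
\[
U\coloneqq\varphi_\ell*u .
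\]
For a function $\Phi:\R\to\R$, we write
\[
\langle\Phi\rangle_\ell(x)\coloneqq\frac1\rho\sum_j\varphi_\ell(x-X_j)\Phi(v_j).
\]
We will use the interior gradient estimate on balls of radius $\rho^{-1/2}$, that is,
\begin{equation}\label{eq:interp}
\|\nabla w\|_\infty\leq C\rho^{1/2}\big(\|w\|_\infty+\rho^{-1}\|\Delta w\|_\infty\big)\qquad\text{for }w:\R^3\to\R .
\end{equation}

\begin{lemma}[Uniform estimates for the near field]\label{lem:near}
Consider a $(K,\eta_0)$-bounded state and set $Z\coloneqq1+\|U\|_\infty$ and $\Sigma\coloneqq\max_i\|\sigma_i\|_{3+\alpha}$. Let $\delta$ be small enough, depending only on $A$ and $K$. Then, every present particle satisfies
\begin{gather}
\label{eq:near1} \|g_i-R_iU(X_i)\|_{2+\alpha}\leq CR_i\delta Z,\\
\label{eq:near2} |\dot v_i-R_iU(X_i)+1|+R_i^2|\dot\xi_i|\leq C(\delta+\Sigma)Z,
\end{gather}
where $\dot v_i=R_i^2\dot R_i$ and $\dot\xi_i$ are given by \eqref{eq:trans}. Moreover, in $\R^3$,
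\begin{gather}
\label{eq:near3} \Big|-\frac1{4\pi\rho}\Delta U+\langle r\rangle_\ell\,U-\langle\one_+\rangle_\ell\Big|\leq C(\delta+\Sigma)Z,\\
\label{eq:near4} |u-U|\leq CZ\big(\delta+\dist(\cdot,\Gamma)^{-1}\big).
\end{gather}
The constant $C$ depends only on $A$ and $K$.
\end{lemma}
\begin{proof}
We introduce the finite numbers
\[
Q\coloneqq\max_i|\mu_i|(\R^3),\qquad E\coloneqq\max_i\sup_{B_i}|h_i-U(X_i)|,
\]
where $i$ runs over the present particles.

\paragraph{$\bullet$ Splitting of the potential}
Let $G_\ell\coloneqq G-\varphi_\ell*G$. Since $\varphi$ is radial, Newton's theorem gives $0\leq G_\ell\leq G$ and $G_\ell(x)=0$ for $|x|\geq\ell$. The distribution $\Delta G_\ell$ equals $\varphi_\ell$ minus the Dirac measure. Thus, \eqref{eq:mu} implies
\begin{equation}\label{eq:split}
u=U-\sum_jG_\ell*\mu_j,\qquad h_i=U+(\varphi_\ell*G)*\mu_i-\sum_{j\neq i}G_\ell*\mu_j .
\end{equation}
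Let $x\in\R^3$ and let $X_i$ be a nearest point to $x$ among all $X_j$. For $j\neq i$, we get from \eqref{eq:count} and $\delta\leq(18K)^{-1}$
\[
\dist(x,\Gamma_j)\geq\tfrac12|X_i-X_j|-3K\geq\tfrac13|X_i-X_j|.
\]
Hence, only indices with $|X_i-X_j|\leq3\ell$ contribute at $x$, and \eqref{eq:A2} yields
\begin{equation}\label{eq:others}
\sum_{j\neq i}|G_\ell*\mu_j(x)|\leq CQ\delta .
\end{equation}

\paragraph{$\bullet$ Estimates of $Q$ and $E$}
We have
\begin{equation}\label{eq:DeltaU}
\Delta U(x)=\sum_j\int\varphi_\ell(x-x')\,d\mu_j(x').
\end{equation}
By \eqref{eq:count}, at most $C\rho\ell^3$ terms are non-zero, so that $|\Delta U|\leq C\rho Q$. Then, \eqref{eq:interp} and \eqref{eq:A1} give
\begin{equation}\label{eq:gradU}
\ell\|\nabla U\|_\infty\leq C\delta(Z+Q).
\end{equation}
Since $|\varphi_\ell*G|\leq C/\ell\leq C\delta$, we infer $E\leq C\delta(Z+Q)$ from \eqref{eq:split}, \eqref{eq:others} and \eqref{eq:gradU}. The interior estimates for the harmonic function $h_i-U(X_i)$ show
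\[
\|g_i-R_iU(X_i)\|_{2+\alpha}\leq CR_iE .
\]
Inserting this in \eqref{eq:flux}, we obtain with Lemma \ref{lem:shape}
\begin{equation}\label{eq:density}
\big\|R_i^2[\partial_nu]\circ\psi_i-(R_iU(X_i)-1)\big\|_\alpha\leq C(E+\Sigma Z).
\end{equation}
The surface element of $\Gamma_i$ is $R_i^2(1+O(\Sigma))$ times that of $\Sp$. Therefore, $Q\leq C(Z+E)$. For small $\delta$, we conclude
\[
Q\leq CZ,\qquad E\leq C\delta Z .
\]
This proves \eqref{eq:near1}. The estimate \eqref{eq:near2} follows with \eqref{eq:trans}--\eqref{eq:M0}, and \eqref{eq:near4} follows from \eqref{eq:split}--\eqref{eq:others}.

\paragraph{$\bullet$ The equation for $U$}
In \eqref{eq:DeltaU}, we replace $\varphi_\ell(x-x')$ by $\varphi_\ell(x-X_j)$. The total error is at most $C\rho\ell^3\ell^{-4}Q\leq C\rho\delta Z$. For $|X_j-x|\leq\ell$, the estimates \eqref{eq:density} and \eqref{eq:gradU} give
\[
\mu_j(\R^3)=4\pi\big(r(v_j)U(x)-\one_+(v_j)\big)+O\big((\delta+\Sigma)Z\big),
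\]
which holds trivially for extinct particles. Summation yields \eqref{eq:near3}.
\end{proof}

Now we show that the particles stay round as long as $U$ is bounded. No lower bound on the radii is needed.

\begin{prop}[Uniform estimate for the shapes]\label{prop:round}
Let $\delta$ be as in Lemma \ref{lem:near}. Consider a solution on $[0,T']\subset[0,T]$ with the initial data \eqref{eq:init} which is $(K,\eta_0)$-bounded and satisfies $\|U(t)\|_\infty\leq K$ at all times. Then,
\[
\|\sigma_i(t)\|_{3+\alpha}\leq C\delta
\]
for all present particles, where $C$ depends only on $A$, $K$ and $T$.
\end{prop}
\begin{proof}
We fix $i$ and set $y(t)\coloneqq\sup_{[0,t]}\|\sigma_i\|_{3+\alpha}$. Since $\M_\perp(0)1=0$, the estimate \eqref{eq:near1} implies
\[
\|\M_\perp(\sigma_i)g_i\|_{1+\alpha}\leq CR_i(y+\delta).
\]
We write \eqref{eq:sigma} in the time $\tau(t)\coloneqq\int_0^tR_i^{-3}$ and apply Lemma \ref{lem:maxreg}. The extinction of other particles causes only finitely many discontinuities of the right-hand side, which the lemma permits. With \eqref{eq:A4}, \eqref{eq:N} and an absolute constant $C'$, we get
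\[
y(t)\leq C'\delta+C'\eta_0\,y(t)+C\Big(\int_0^{\tau(t)}R_i^4(y+\delta)^4\,d\tau\Big)^{1/4}.
\]
We may assume $C'\eta_0\leq\frac12$. Because $R_i^4\,d\tau=R_i\,dt$ and $R_i\leq K$, it follows that
\[
y(t)^4\leq C\delta^4+C\int_0^ty(t')^4\,dt'.
\]
Gronwall's lemma completes the proof.
\end{proof}

\section{Derivation of the limit problem}
The estimates \eqref{eq:near2}--\eqref{eq:near3} suggest the following problem, which is the model of \cite{NO01} written along characteristics.

Find a continuous function $\Theta:[0,T]\times\T\to[0,\infty)$ such that, for every $t$,
\begin{equation}\label{eq:lim1}
-\frac1{4\pi\rho}\Delta\Theta+\langle r\rangle\,\Theta=\langle\one_+\rangle\quad\text{weakly in }\T,
\end{equation}
where
\begin{gather}
\label{eq:lim2} \partial_t\V(t,x,s)=r(\V(t,x,s))\,\Theta(t,x)-1,\qquad\V(0,x,s)=s,\\
\label{eq:lim3} \langle\Phi\rangle(t,x)\coloneqq\int_0^A\Phi(\V(t,x,s))f_0(x,s)\,ds .
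\end{gather}
As in \eqref{eq:vi}, a characteristic continues with slope $-1$ after it has reached zero. Neither $r$ nor $\one_+$ is Lipschitz continuous. The next lemma compensates for this (cf.~\cite{NP00} for related estimates).

\begin{lemma}\label{lem:ode}
Let $M\geq1$ and let $\theta:[0,T]\to[0,M]$ be measurable. For $s\in[0,A]$, the problem $\partial_t\V=r(\V)\theta-1$, $\V(0,s)=s$ has a unique solution, and
\begin{equation}\label{eq:rbound}
r(\V(t,s))^2\leq r(A)^2+2\int_0^t\theta .
\end{equation}
In particular, $\V\leq v_{\max}$ for a number $v_{\max}$ depending only on $A,M,T$. Moreover, the following holds.
\begin{enumerate}
\item If $v$ is absolutely continuous with $v(0)=s$ and $\dot v=r(v)\theta-1+e$, then
\[
|v(t)-\V(t,s)|\leq C\int_0^t|e|,
\]
where $C$ depends only on $M$ and $T$.
\item If $\Phi\geq0$ is non-decreasing and $\omega\in[0,1]$, then
\[
\int_0^A\Phi(\V(t,s)+\omega)-\Phi(\V(t,s)-\omega)\,ds\leq2\omega\,\Phi(v_{\max}+1).
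\]
\end{enumerate}
\end{lemma}
\begin{proof}
Carath\'eodory's theorem gives a solution. While it is positive, we have $\partial_t(r(\V)^2/2)=\theta-1/r(\V)$, which yields \eqref{eq:rbound}. For all $v\in\R$ and $\bar v\neq0$,
\[
|r(v)-r(\bar v)|\leq C|\bar v|^{-2/3}|v-\bar v|.
\]
For $\bar v>0$, this follows by factorising $r(v)^3-r(\bar v)^3$. For $\bar v<0<v$, it follows from $v^{1/3}|\bar v|^{2/3}\leq v+|\bar v|$. Furthermore, $\partial_t\V\leq-\frac12$ as soon as $r(\V)\leq(2M)^{-1}$. Hence, $\int_0^T|\V|^{-2/3}\,dt\leq C$, and Gronwall's lemma gives (1) as well as the uniqueness.

By uniqueness, the solutions are ordered like their initial values. Since $r$ is non-decreasing and $\theta\geq0$, we get $\V(t,s)-\V(t,s')\geq s-s'$ for $s\geq s'$. Thus, the image of the Lebesgue measure under $\V(t,\cdot)$ has density at most $1$. The integral in (2) is therefore bounded by
\[
\int_{-T}^{v_{\max}}\Phi(v+\omega)-\Phi(v-\omega)\,dv\leq\int_{v_{\max}-\omega}^{v_{\max}+\omega}\Phi(v)\,dv .\qedhere
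\]
\end{proof}

The well-posedness of the inhomogeneous LSW model has been studied in \cite{NV04b}. We give a proof under our assumptions, because we need the bound \eqref{eq:screen} with a constant independent of $L$ and $\rho$.

\begin{prop}[Solution of the limit problem]\label{prop:limit}
Assume \eqref{eq:f0}. Then, \eqref{eq:lim1}--\eqref{eq:lim3} has a unique solution. There is a constant $M\geq1$, depending only on $A$ and $T$, such that $\Theta\leq M$ and, for all $t\in[0,T]$ and $F\in L^\infty(\T)$,
\begin{equation}\label{eq:screen}
\Big\|\Big(-\frac1{4\pi\rho}\Delta+\langle r\rangle(t)\Big)^{-1}F\Big\|_\infty\leq M\|F\|_\infty .
\end{equation}
If $f_0$ does not depend on $x$, then neither does $\Theta$.
\end{prop}
\begin{proof}
We abbreviate $\kappa\coloneqq(4\pi\rho)^{-1}$, $a\coloneqq\langle r\rangle$ and $b\coloneqq\langle\one_+\rangle\leq A^2$.

\paragraph{$\bullet$ A supersolution}
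Let $\Theta$ be a solution on $[0,t_0]\subset[0,T]$. We define
\[
w(t,x)\coloneqq\tfrac12r(A)^2+\int_0^t\Theta(t',x)\,dt',\qquad m\coloneqq\langle r^3/3\rangle .
\]
By \eqref{eq:lim2} and \eqref{eq:lim1}, $\partial_tm=a\Theta-b=\kappa\Delta\Theta$, so that $\kappa\Delta w=m-m(0)$. By \eqref{eq:rbound}, $r(\V)^2\leq2w$, so that $m\leq\frac23aw$. Together with \eqref{eq:f0}, this gives
\begin{equation}\label{eq:super}
(-\kappa\Delta+a)w=m(0)-m+aw\geq m(0)\geq A^{-1}.
\end{equation}
Integration over $\T$ shows that $a(t)\geq0$ does not vanish almost everywhere. Hence, $-\kappa\Delta+a$ is invertible and obeys the weak comparison principle. From \eqref{eq:super}, we get
\[
|(-\kappa\Delta+a)^{-1}F|\leq A\|F\|_\infty\,w .
\]
For $F=b$, this means $\partial_tw=\Theta\leq A^3w$. Thus, $w\leq W\coloneqq\frac12r(A)^2e^{A^3T}$, and both bounds hold with $M\coloneqq A^3W$.

\paragraph{$\bullet$ Continuation}
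Let a solution on $[0,t_0]$ be given, where $t_0=0$ is allowed. For a continuous function $\tilde\Theta:[t_0,t_0+\e]\times\T\to[0,2M]$, we continue the characteristics with $\tilde\Theta$ and compute $\tilde a,\tilde b$ by \eqref{eq:lim3}. The characteristics have bounded speed. By Lemma \ref{lem:ode}(2), $\tilde a$ and $\tilde b$ are therefore Lipschitz continuous in time, with a constant depending only on $A$ and $T$. Hence, \eqref{eq:super} gives $(-\kappa\Delta+\tilde a(t))w(t_0)\geq(2A)^{-1}$ for small $\e$, and the inverse of this operator has norm at most $2AW$ on $L^\infty(\T)$.

It follows that $\tilde\Theta\mapsto(-\kappa\Delta+\tilde a)^{-1}\tilde b$ maps our set of functions into itself. By both parts of Lemma \ref{lem:ode}, its Lipschitz constant in the supremum norm is at most $C\e$. Thus, it is a contraction for an $\e$ depending only on $A$ and $T$, and finitely many steps give existence and uniqueness. If $f_0$ is independent of $x$, the map preserves functions which are independent of $x$.
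\end{proof}

From now on, all constants depend only on $A$ and $T$. We write
\[
\bar v_i(t)\coloneqq\V(t,X_i,v_i^0)
\]
for the characteristic which belongs to particle $i$.

\begin{thm}\label{thm:main}
For every $A\geq1$ and $T>0$, there are $\delta_0>0$ and $C$ with the following property. Let $L$, $N$ and $\rho$ be arbitrary and assume \eqref{eq:f0}--\eqref{eq:A4} with $\delta\leq\delta_0$. Then, \eqref{eq:MS1}--\eqref{eq:init} has a unique solution on $[0,T]$. It has the form $\Gamma_i=S(\xi_i,R_i,\sigma_i)$ and satisfies, for every $t\in[0,T]$,
\begin{align}
\label{eq:main1} |v_i(t)-\bar v_i(t)|&\leq C\delta&&\text{for all particles},\\
\label{eq:main2} |\xi_i(t)-X_i|+\|\sigma_i(t)\|_{3+\alpha}&\leq C\delta&&\text{for all present particles},\\
\label{eq:main3} \|\varphi_\ell*u(t)-\Theta(t)\|_\infty&\leq C\delta .
\end{align}
\end{thm}

For the proof, we transport the assumption \eqref{eq:A3} to later times.

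\begin{lemma}\label{lem:sample}
Let $\delta$ be small enough, $t\in[0,T]$ and $\omega\in[0,\frac12]$. Let $w_j$ be numbers with $|w_j-\bar v_j(t)|\leq\omega$, and let $\Phi\geq0$ be non-decreasing. Then, for every $x$,
\[
\Big|\frac1\rho\sum_j\varphi_\ell(x-X_j)\Phi(w_j)-\langle\Phi\rangle(t,x)\Big|\leq C(\delta+\omega)\,\Phi(v_{\max}+1).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:lim1}, $|\Delta\Theta|\leq C\rho$. Hence, \eqref{eq:interp} and \eqref{eq:A1} give $\ell\|\nabla\Theta\|_\infty\leq C\delta$. For $|X_j-x|\leq\ell$, Lemma \ref{lem:ode}(1) then shows
\[
|w_j-\V(t,x,v_j^0)|\leq\omega'\coloneqq\omega+C\delta\leq1 .
\]
Thus, $\Phi(w_j)$ lies between $\Phi_-(v_j^0)$ and $\Phi_+(v_j^0)$, where $\Phi_\pm(s)\coloneqq\Phi(\V(t,x,s)\pm\omega')$. These functions are non-decreasing, so that their superlevel sets are intervals ending at $A$. The layer-cake formula and \eqref{eq:A3} yield
\[
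\Big|\frac1\rho\sum_j\varphi_\ell(x-X_j)\Phi_\pm(v_j^0)-\int_0^A\Phi_\pm(s)f_0(x,s)\,ds\Big|\leq\delta\,\Phi(v_{\max}+1).
\]
By Lemma \ref{lem:ode}(2), the integral differs from $\langle\Phi\rangle(t,x)$ by at most $2A\omega'\Phi(v_{\max}+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We fix $K\coloneqq1+\max\{M,r(v_{\max}+1)\}$. For a number $\eta\leq\eta_0$ chosen below, we call a solution on $[0,T']\subset[0,T]$ \emph{admissible} if, at all times, it is $(K,\eta)$-bounded and
\[
\omega(t)\coloneqq\max_i|v_i(t)-\bar v_i(t)|\leq\eta .
\]
First, we show that every admissible solution satisfies \eqref{eq:main1}--\eqref{eq:main3} on $[0,T']$.

\paragraph{$\bullet$ Estimate of the mean field}
We apply Lemma \ref{lem:sample} with $w_j=v_j(t)$ to $\Phi=r$ and $\Phi=\one_+$, insert the result in \eqref{eq:near3} and subtract \eqref{eq:lim1}. This gives
\[
\Big|\Big(-\frac1{4\pi\rho}\Delta+\langle r\rangle\Big)(U-\Theta)\Big|\leq C(\delta+\Sigma+\omega)Z .
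\]
With \eqref{eq:screen} and $Z\leq1+M+\|U-\Theta\|_\infty$, we obtain
\[
\|U-\Theta\|_\infty\leq C_1(\delta+\Sigma+\omega)\big(1+\|U-\Theta\|_\infty\big),
\]
where $C_1$ does not depend on $\eta$. We fix $\eta$ such that $3C_1\eta\leq\frac12$ and require $\delta_0\leq\eta$. Then,
\begin{equation}\label{eq:field}
\|U(t)-\Theta(t)\|_\infty\leq2C_1\big(\delta+\Sigma(t)+\omega(t)\big)\leq1 .
\end{equation}
This argument is carried out at each instant separately. Therefore, it is not affected by the jumps of $u$ at the extinction times.

\paragraph{$\bullet$ Estimate of the parameters}
By \eqref{eq:field}, $\|U\|_\infty\leq K$, and Proposition \ref{prop:round} gives $\Sigma\leq C\delta$. From \eqref{eq:near2} and \eqref{eq:field}, we get
\begin{equation}\label{eq:vdot}
\dot v_i=r(v_i)\Theta(t,X_i)-1+e_i,\qquad|e_i|\leq C(\delta+\omega).
\end{equation}
After extinction, this holds with $e_i=0$ due to \eqref{eq:vi}. Lemma \ref{lem:ode}(1) yields $\omega(t)\leq C\int_0^t(\delta+\omega)$, and Gronwall's lemma gives $\omega\leq C\delta$. This proves \eqref{eq:main1} and \eqref{eq:main3}.

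For small $\delta_0$, \eqref{eq:vdot} shows that $\dot v_i\leq-\frac12$ whenever $R_i\leq(4M)^{-1}$. Hence, the integral of $R_i^{-2}=(3v_i)^{-2/3}$ over the lifetime of the particle is at most $C$. By \eqref{eq:near2},
\begin{equation}\label{eq:drift}
\int_0^{\min\{t_i,T'\}}|\dot\xi_i|\,dt\leq C\delta ,
\end{equation}
which completes the proof of \eqref{eq:main2}.

\paragraph{$\bullet$ Uniqueness and continuation}
We decrease $\delta_0$ such that the bounds $C\delta$ in \eqref{eq:main1}--\eqref{eq:main2} are at most $c_0\eta$. Then, Proposition \ref{prop:local} applies at every time of an admissible solution. Consequently, such a solution coincides with every other solution on their common interval of existence. Indeed, agreement before a time $t$ implies agreement at $t$ by continuity, and thus slightly beyond $t$.

Let $T^*$ be the supremum of all $T'\leq T$ for which an admissible solution exists. It is positive by Proposition \ref{prop:local}. By \eqref{eq:vdot} and \eqref{eq:drift}, the $v_i$ and $\xi_i$ converge as $t\uparrow T^*$. A particle whose radius tends to zero shrinks to a point, and we set $t_i\coloneqq T^*$. For the other particles, $\dot R_i$, $\dot\xi_i$ and $\|\dot\sigma_i\|_\alpha$ remain bounded by \eqref{eq:trans}. Thus, their shapes converge, and the limits satisfy \eqref{eq:main2} by lower semicontinuity of the norm. At least one particle remains, since the total volume is conserved.

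Hence, we have an admissible solution on $[0,T^*]$ whose final state is $(K,c_0\eta)$-bounded with $\omega(T^*)\leq c_0\eta$. If $T^*<T$, Proposition \ref{prop:local} extends it. The extension is admissible for a short time because $\omega$ is continuous, which contradicts the definition of $T^*$. Therefore, $T^*=T$.
\end{proof}

\section{Back-transformation}
It remains to express the result by quantities which do not refer to the transformation. Let $f(t,x,v)\,dv$ be the image of $f_0(x,s)\,ds$ under $\V(t,x,\cdot)$, restricted to $v>0$. By the proof of Lemma \ref{lem:ode}, this measure has a density $f\leq A$.

\begin{thm}[Homogenised limit problem]\label{thm:back}
The pair $(f,\Theta)$ solves, in the sense of distributions and with $f(0)=f_0$,
\begin{align}
\label{eq:LSW1} \partial_tf+\partial_v\big((r(v)\Theta-1)f\big)&=0&&\text{in }(0,T)\times\T\times(0,\infty),\\
\label{eq:LSW2} -\Delta\Theta+4\pi\rho\int_0^\infty(r(v)\Theta-1)f\,dv&=0&&\text{in }(0,T)\times\T .
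\end{align}
Under the assumptions of Theorem \ref{thm:main}, the solution of the Mullins--Sekerka problem satisfies
\begin{gather}
\label{eq:back1} \big||P_i(t)|-4\pi\max\{\bar v_i(t),0\}\big|\leq C\delta,\qquad|\min\{t_i,T\}-\min\{\bar t_i,T\}|\leq C\delta,\\
\label{eq:back2} \Big|\frac1\rho\sum_{j:\,|P_j(t)|>4\pi s}\varphi_\ell(x-X_j)-\int_s^\infty f(t,x,v)\,dv\Big|\leq C\delta,\\
\label{eq:back3} |u(t,x)-\Theta(t,x)|\leq C\big(\delta+\dist(x,\Gamma(t))^{-1}\big)
\end{gather}
for all $i$, $t\in[0,T]$, $x\in\R^3$ and $s\geq0$. Here, $\bar t_i$ is the zero of $\bar v_i$, or $\infty$ if there is none. The constant $C$ depends only on $A$ and $T$.
\end{thm}
\begin{proof}
Differentiating a test function along \eqref{eq:lim2} gives \eqref{eq:LSW1}, while \eqref{eq:LSW2} is a restatement of \eqref{eq:lim1}. For present particles, \eqref{eq:main2} gives $|P_i|=4\pi v_i(1+O(\delta))$, so that the first part of \eqref{eq:back1} follows from \eqref{eq:main1}. Both $v_i$ and $\bar v_i$ have slope $-1$ after their zero. Evaluating \eqref{eq:main1} at the later of the two truncated times gives the second part.

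For \eqref{eq:back2}, we apply Lemma \ref{lem:sample} to $\Phi=\one_{(s,\infty)}$, with $w_j=|P_j|/(4\pi)$ for present particles and $w_j=v_j$ for extinct ones. Finally, \eqref{eq:back3} follows from \eqref{eq:near4} and \eqref{eq:main3}.
\end{proof}

If $f_0$ is independent of $x$, then \eqref{eq:LSW2} reduces to
\begin{equation}\label{eq:classical}
\Theta(t)=\frac{\int_0^\infty f(t,v)\,dv}{\int_0^\infty r(v)f(t,v)\,dv}.
\end{equation}
Thus, the mean field is the reciprocal of the mean radius, and we recover the classical LSW model for every size of the system.

We conclude with three classes of data. For $\rho=N/L^3$, the number $N/L=\rho L^2$ is the squared ratio of the system size to the screening length.

\begin{cor}\label{cor:examples}
Let $\rho=N/L^3$, let $f_0$ satisfy \eqref{eq:f0} and $\int_\T\int_0^Af_0\,dv\,dx=L^3$, and let the initial particles be balls. In each of the following cases, \eqref{eq:A1}--\eqref{eq:A4} hold with $\delta=C\gamma$ if $\gamma$ is small enough. Hence, Theorems \ref{thm:main} and \ref{thm:back} hold with the error $C\gamma$.
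\begin{enumerate}
\item \emph{Arbitrary arrangements below the screening length.} Let $N\geq2$, let $f_0$ be independent of $x$ and assume, with indices running over one period,
\[
\max_i\sum_{j\neq i}\frac1{\dist_\T(X_i,X_j)}\leq\gamma^4,\qquad\sup_{s\geq0}\Big|\frac{\#\{j\mid v_j^0>s\}}N-\int_s^\infty f_0\Big|\leq\gamma .
\]
\item \emph{Independent particles.} Let the $N$ pairs $(X_i,v_i^0)$ be independent with density $L^{-3}f_0$. With $L_*\coloneqq\min\{L,\rho^{-1/2}\}$, assume
\[
\int_0^A|f_0(x,v)-f_0(x',v)|\,dv\leq A|x-x'|/L_* .
\]
Then, the assertion holds for $\gamma\coloneqq N^{-1/12}+(N\rho)^{1/4}$ with probability at least $1-C\gamma$.
\item \emph{Large lattices.} Let $L\geq\rho^{-1/2}$ be a multiple of $\rho^{-1/3}$, let the $X_i$ be the points of $\rho^{-1/3}\Z^3$, and let the $N$ values $v_i^0$ be independent with a density $f_0$ which does not depend on $x$. Then, the assertion holds for $\gamma\coloneqq\rho^{1/12}$ with probability at least $1-CNe^{-c/\gamma}$.
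\end{enumerate}
\end{cor}
\begin{proof}
Condition \eqref{eq:A4} is trivial. We use the Bernstein and Chernoff inequalities in the following form (cf.~\cite[Chapter 2]{BLM13}). If $Y$ is a sum of independent random variables with values in $[0,B]$ and $\mathbb EY\leq C$, then, for $0<s\leq1$ and $k\geq1$,
\begin{equation}\label{eq:conc}
\mathbb P(|Y-\mathbb EY|>s)\leq2e^{-cs^2/B},\qquad\mathbb P(Y\geq kB)\leq\Big(\frac{e\,\mathbb EY}{kB}\Big)^k .
\end{equation}
We denote the first term in \eqref{eq:A3} by $Y(x,s)$.

\paragraph{$\bullet$ Case (1)}
Distances in $\T$ are at most $L$, so that $N/L\leq2\gamma^4$ and $L\geq1$. For $\ell\coloneqq L/\gamma$, we get $\ell\geq\gamma^{-1}$ and $\rho\ell^2\leq2\gamma^2$, which is \eqref{eq:A1}. In \eqref{eq:A2}, the nearest copies of the other particles contribute at most $\gamma^4$. All remaining copies have distance at least $L/2$ and contribute at most $C\rho\ell^2$. Finally, $\sum_{k\in\Z^3}\varphi_\ell(x-Lk)=L^{-3}(1+O(\gamma))$ as a Riemann sum, which gives \eqref{eq:A3}.

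\paragraph{$\bullet$ Case (2)}
We may assume that $N$ is large and $N\rho\leq1$. Then, $L_*\geq N^{1/2}$ and $\rho L_*^3=\min\{N,\rho^{-1/2}\}\geq N^{1/2}$. We put $\gamma_1\coloneqq N^{-1/12}$ and $\ell\coloneqq\gamma_1L_*$. Thus, \eqref{eq:A1} holds, $6\ell<L$ and $\rho\ell^3\geq\gamma_1^{-3}$.

The expectation of $Y(x,s)$ differs from $\int_s^\infty f_0(x,v)\,dv$ by at most $A\gamma_1$, and its summands are bounded by $C\gamma_1^3$. By \eqref{eq:conc}, a deviation larger than $\gamma_1$ has probability at most $2e^{-c/\gamma_1}$. The function $Y$ is monotone in $s$ and has Lipschitz constant at most $CN/\ell$ in $x$. Hence, it suffices to consider a grid with spacing $\gamma_1$ in $s$ and $\gamma_1\ell/N$ in $x$. Since $(L/\ell)^3\leq N$, the grid has polynomially many points in $N$. Therefore, \eqref{eq:A3} fails with probability at most $C/N$.

For \eqref{eq:A2}, we first consider neighbours within the distance $\gamma_1^{-1}$. The probability that some particle has two of them is at most $CN(\rho\gamma_1^{-3})^2\leq CN^{-1/2}$. The probability that two centres are closer than $(N\rho)^{-1/4}$ is at most $CN\rho(N\rho)^{-3/4}\leq C\gamma$. Outside these events, such neighbours contribute at most $(N\rho)^{1/4}$.

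Conditionally on $X_i$, the remaining terms in \eqref{eq:A2} are independent and bounded by $\gamma_1$. Their sum has expectation at most $C\rho\ell^2\leq C\gamma_1^2$. By \eqref{eq:conc} with $k=24$, it exceeds $24\gamma_1$ with probability at most $CN^{-2}$. Summation over $i$ completes this case.

\paragraph{$\bullet$ Case (3)}
We take $\ell\coloneqq\gamma\rho^{-1/2}=\gamma^{-5}$. Then, \eqref{eq:A1} holds, the sum in \eqref{eq:A2} is at most $C\rho\ell^2=C\gamma^2$, and $\rho\ell^3=\gamma^{-3}$. The lattice spacing equals $\gamma\ell$. Thus, $\mathbb EY(x,s)=\int_s^\infty f_0+O(\gamma)$ as a Riemann sum. Since $Y$ has Lipschitz constant at most $C/\ell$ in $x$, it suffices to consider the $N$ lattice points and $C/\gamma$ values of $s$. For each pair, \eqref{eq:conc} bounds the probability of a deviation larger than $\gamma$ by $2e^{-c/\gamma}$.
\end{proof}

In case (2), the error tends to zero whenever $N\to\infty$ and $N\rho=N^2/L^3\to0$. The latter quantity is the order of the expected number of overlapping pairs of initial balls. The range $1\ll N\ll L^{3/2}$ contains the three regimes $N\ll L$, $N\sim L$ and $N\gg L$. In case (3), the classical model \eqref{eq:LSW1}, \eqref{eq:classical} is valid with an error of order $\rho^{1/12}$ even if the number of particles grows like $\exp(c\rho^{-1/12})$ for a small constant $c$.

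\end{document}
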